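\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\def\rmlabel{\upshape({\itshape \roman*\,})}
\def\alabel{\upshape({\itshape \alph*\,})}
\def\nlabel{\upshape({\itshape \arabic*\,})}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\let\eps=\varepsilon
\let\theta=\vartheta
\let\rho=\varrho
\let\phi=\varphi
\let\lra=\longrightarrow
\def\NN{\mathbb N}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\PP{\mathbb P}
\def\ccA{\mathscr A}
\def\ccC{\mathscr C}
\def\ccE{\mathscr E}
\def\ccI{\mathscr I}
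\def\ccP{\mathscr P}
\def\ccU{\mathscr U}
\def\ccW{\mathscr W}
\def\ccX{\mathscr X}
\newcommand{\spn}[1]{\langle #1\rangle}

\begin{document}
\title{A girth Ramsey theorem for linear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the theorems of Rado and Szemer\'edi hold in sets of integers whose short linear relations are exactly those of forests of solutions. For instance, for every finite Sidon set $B$ there is a Sidon set all of whose dense subsets contain an affine image of $B$. In the case of Rado's theorem we can also arrange that the corresponding density statement fails as badly as possible. This solves the problems of Erd\H os and Newman and of Alon and Erd\H os for all partition regular systems.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $L$ denotes a finite system of homogeneous linear equations with integer coefficients in $s\ge 2$ variables. A solution of $L$ is \emph{proper} if its entries are distinct. For $X\subseteq\NN$ the relation
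\[
	X\lra (L)_r
\]
means that every $r$-colouring of $X$ has a monochromatic proper solution. We call $L$ \emph{regular} if $\NN\lra(L)_r$ holds for every $r$; such systems are the subject of Rado's theorem~\cite{Rado}. We call $L$ \emph{invariant} if it is solved by $(1,\dots,1)$ and has a proper solution. By Szemer\'edi's theorem, an invariant system has proper solutions in every set of positive upper density. We ask how little additive structure a set can have while these theorems remain true inside it.

\subsection{Ramsey sets with few relations}
A set $X\subseteq \NN$ is a \emph{$B_{k,\ell}$-set} if the largest number of unordered representations of an integer as a sum of $k$ elements of $X$ is $\ell$. One speaks of \emph{$B_k$-sets} if $\ell=1$, and of \emph{Sidon sets} if moreover $k=2$. Erd\H os and Newman (see~\cite{E80}) asked for $B_{2,\ell}$-sets in which every finite colouring has a colour class that is again a $B_{2,\ell}$-set. Ne\v set\v ril and R\"odl~\cite{NR85} constructed them for all $\ell$, and Reiher, R\"odl, and Schacht~\cite{RRS} did so for all $k$ and $\ell$. The sets in~\cite{RRS} consist of differences along the edges of a graph. Their short relations are controlled by the girth Ramsey theorem of Reiher and R\"odl~\cite{RR}, which provides Ramsey graphs that are locally forests of copies of the target graph. This method is tied to equations that come from cycles in graphs, and it does not reach $x+y=2z$.

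For other systems there are the restricted van der Waerden theorem of Spencer~\cite{Sp} and of Ne\v set\v ril and R\"odl~\cite{NR76}, and the sparse theorems of Pr\"omel and Voigt~\cite{PV} and of Leader and Russell~\cite{LR}. These exclude larger structures of the same kind, or short cycles formed by solutions. They do not govern unrelated equations such as $x+y=z+w$, whose solutions abound in the Hales--Jewett cubes commonly used in this area. Our aim is to govern all short equations at once. The following notion describes those that have to remain.

\begin{dfn}[Forests of solutions]\label{dfn:forest}
An \emph{$s$-graph} consists of a set of vertices and a set of $s$-tuples of distinct vertices, called edges. It is a \emph{forest} if it is finite and its vertex-edge incidence graph is acyclic. Regard the vertices of a forest as variables and impose $L$ on every edge. The rational linear combinations of the resulting equations are said to be \emph{forced}.

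A set $X\subseteq\NN$ is \emph{$(L,h)$-sparse} if every $S\subseteq X$ with $|S|\le h$ admits an injection $\psi$ into the vertex set of a forest such that for all integers $c_x\in[-h,h]$ we have
\[
	\sum_{x\in S}c_xx=0
	\quad\Longleftrightarrow\quad
	\text{the equation }\sum_{x\in S}c_x\psi(x)=0\text{ is forced}.
\]
\end{dfn}

Trees of solutions already appear in~\cite{LR}, as the conjectural reason why regularity for one system entails regularity for another. They cannot be avoided.

\begin{fact}\label{f:unavoidable}
If $X\lra(L)_r$ for every $r$, then every forest has an injection into $X$ that sends edges to solutions of $L$.
\end{fact}

\subsection{Colouring and density}
Prompted by a problem of Pisier~\cite{Pi}, Alon and Erd\H os~\cite{AE} asked whether a set is a finite union of Sidon sets provided that each of its finite subsets contains a Sidon set of proportional size. The answer is negative~\cite{NRS}. The sets of~\cite{RRS} are counterexamples with $B_k$-subsets of proportion $\frac{k-1}{2k}$, and for $\ell=2$ this was raised in~\cite{RRS2} to any constant below $1-\frac1{2k}$. Reiher, R\"odl, and Sales~\cite{RRSa} settled the analogous question for arithmetic progressions.

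To pose the question in general, let $\ccE$ be a family of forbidden systems. A set of integers is \emph{$\ccE$-free} if it contains no proper solution of a system in $\ccE$. In a forest, a solution of such a system is a tuple of distinct vertices for which all its equations are forced. We call $\ccE$ \emph{local} if every such tuple in every forest lies within one edge.

For a nonempty family $\ccI$ of subsets of $[s]$ that is closed under taking subsets, let $\mu(\ccI)$ be the largest $\mu$ such that some random member of $\ccI$ contains each $i\in[s]$ with probability at least $\mu$. We write $\mu(L,\ccE)$ for this number when $\ccI$ consists of the sets containing no solution of a system from $\ccE$ in the forest with the single edge $(1,\dots,s)$.

\subsection{Main results}
Our first result is a girth version of Szemer\'edi's theorem.

\begin{thm}\label{thm:density}
For every invariant system $L$, every $h\in\NN$, and every $\delta>0$ there is a finite nonempty $(L,h)$-sparse set $X\subseteq\NN$ such that every $Y\subseteq X$ with $|Y|\ge\delta|X|$ contains a proper solution of $L$.
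\end{thm}

The second one is a girth version of Rado's theorem, in which density behaves in the opposite way. A set is \emph{$h$-independent} if no nontrivial equation with at most $h$ variables and integer coefficients in $[-h,h]$ has a proper solution in it.

\begin{thm}\label{thm:main}
For every regular system $L$ in $s$ variables, every $h\in\NN$, and every $\eps>0$ there is a set $X\subseteq\NN$ with the following properties.
\begin{enumerate}[label=\rmlabel]
\item\label{it:ramsey} We have $X\lra(L)_r$ for every $r$.
\item\label{it:sparse} The set $X$ is $(L,h)$-sparse.
\item\label{it:indep} Every finite $Y\subseteq X$ has an $h$-independent subset of size at least $(\frac1s-\eps)|Y|$.
\item\label{it:local} Let $\ccE$ be a local family of systems with at most $h$ variables and coefficients in $[-h,h]$. Then for any nonnegative weights on a finite set $Y\subseteq X$, some $\ccE$-free subset of $Y$ carries a proportion of at least $\mu(L,\ccE)-\eps$ of the total weight.
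\end{enumerate}
\end{thm}

By Fact~\ref{f:unavoidable}, clause~\ref{it:sparse} cannot be improved: every pattern of short relations occurring in $X$ occurs in all sets satisfying~\ref{it:ramsey}. The constant $\mu(L,\ccE)$ in~\ref{it:local} is optimal as well. Indeed, by linear programming duality, any single proper solution of $L$ can be weighted so that no $\ccE$-free subset carries a larger proportion.

We record some special cases. The first follows from Theorem~\ref{thm:density}.

\begin{cor}\label{cor:sidon}
For every $k\ge2$, every finite $B_k$-set $B$ with $|B|\ge2$, and every $\delta>0$ there is a finite nonempty $B_k$-set $X$ such that every $Y\subseteq X$ with $|Y|\ge\delta|X|$ contains a set $a+bB$ with $a,b\in\QQ$ and $b\ne0$.
\end{cor}

\begin{cor}\label{cor:examples}
Let $\eps>0$ and let $h$ be sufficiently large. The set $X$ from Theorem~\ref{thm:main} has the following properties.
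\begin{enumerate}[label=\alabel]
\item\label{it:exa} Let $L$ be one regular equation with $s\ge3$ nonzero coefficients. Then every finite $Y\subseteq X$ has a subset of size at least $(1-\frac1s-\eps)|Y|$ without proper solutions. Moreover, the only nontrivial equations with fewer than $2s-2$ terms and coefficients in $[-h,h]$ that have proper solutions in $X$ are, up to the order of the variables, multiples of $L$.
\item\label{it:exb} Let $L$ describe progressions of length $s$ and let $3\le j\le s$. Then every finite $Y\subseteq X$ has a subset of size at least $(1/\chi^*-\eps)|Y|$ without progressions of length $j$, where $\chi^*$ is the fractional chromatic number of the hypergraph of such progressions in $[s]$.
\item\label{it:exc} Let $L$ state that $\ell\ge2$ sums of $k\ge2$ variables each are equal. Then $X$ is a $B_{k,\ell}$-set, and every finite $Y\subseteq X$ contains a $B_k$-set of size at least $(1-\frac{\ell-1}{k\ell}-\eps)|Y|$.
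\end{enumerate}
\end{cor}

The case $j=s$ of~\ref{it:exb} is the theorem of~\cite{RRSa}, and~\ref{it:exc} is the setting of~\cite{RRS}. We do not address the case $\eps=0$, nor the optimal constants for families that are not local.

We work with vectors and return to the integers only in \S\ref{sec:proofs}. The key step, Lemma~\ref{lem:lift}, glues finitely many linear copies of a given set of vectors so that each point lies in many copies, although the result is locally a free amalgam. Its proof attaches vectors to the faces of a locally chordal graph. Unwanted relations are then removed one at a time by random selection. This procedure, including its shared and private points, its weights, and the final averaging, is adapted from the recent proof of the girth Ramsey theorem by Hubi\v cka and Ne\v set\v ril~\cite{HN}. In \S\ref{sec:partite} the outcome serves as the partite lemma of a partite construction in the sense of Ne\v set\v ril and R\"odl. As in~\cite{RRSa,RRS2}, we run this construction over a hypergraph with large chromatic number and large independent sets.

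\section{Local Ramsey theory for vectors}\label{sec:vectors}

\subsection{Forests of configurations}
A \emph{configuration} is a finite set of nonzero, pairwise nonproportional vectors in a rational vector space, together with a graph on this set. Subsets carry the induced graph, and $\spn A$ denotes the linear span of $A$. An \emph{isomorphism} is a graph isomorphism that extends to a linear isomorphism of the spans, and an \emph{embedding} is an isomorphism onto a subset. A configuration is \emph{complete} if its graph is complete, and \emph{affine} if some linear functional equals $1$ on all its points.

We say that $A=A_1\cup A_2$ is a \emph{free union} if
\[
	|A_1\cap A_2|\le1\,,\qquad \spn{A_1}\cap\spn{A_2}=\spn{A_1\cap A_2}\,,
\]
and every edge lies in $A_1$ or in $A_2$. For a configuration $P$ with $|P|\ge2$, a \emph{$P$-forest} is a configuration built from copies of $P$, its \emph{members}, by repeated free unions. Three properties follow at once by induction:
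\begin{enumerate}
\item[$\bullet$] the incidence graph of points and members is acyclic,
\item[$\bullet$] every clique lies in a member,
\item[$\bullet$] and every linear relation is a sum of relations within members.
\end{enumerate}

Fix a complete configuration $F$ with $|F|\ge2$, and let $\ccC$ be the class of configurations that embed into $F$-forests. It contains all configurations with at most two points and is closed under taking subsets. It is also closed under free unions. Indeed, if $A_1$ and $A_2$ embed into $F$-forests $T_1$ and $T_2$, we form the free union of these forests in $\spn{T_1}\oplus\spn{T_2}$, modulo the difference of the two images of the common point if there is one. A configuration is \emph{$(F,n)$-sparse} if all its subsets with at most $n$ points belong to $\ccC$.

\begin{fact}\label{f:local}
Let $n\ge2$ and let $P$ be $(F,n-1)$-sparse. If $S$ is a subset of a $P$-forest with $|S|\le n$ and $S\notin\ccC$, then $|S|=n$ and $S$ lies in one member. In particular, if $P$ is $(F,n)$-sparse, then so is every $P$-forest.
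\end{fact}

\begin{proof}
Arguing by induction, we consider a free union $T_1\cup T_2$ of $(F,n-1)$-sparse configurations and a subset $S$ with at most $n$ points that is contained in neither. We have to show $S\in\ccC$. Put $S_i=(S\cap T_i)\cup(T_1\cap T_2)$. If $|S_1|,|S_2|<n$, then the free union $S_1\cup S_2\supseteq S$ belongs to $\ccC$. If, say, $|S_1|\ge n$, then $S$ misses $T_1\cap T_2$ and has exactly one point $u$ outside $T_1$. This point does not lie in $\spn{T_1}$ and has no neighbour in $S$. So $S$ is the free union of $\{u\}\in\ccC$ and $S\setminus\{u\}\in\ccC$.
\end{proof}

The goal of this section is the following statement.

\begin{prop}\label{prop:affine}
Let $F$ be a complete affine configuration with $|F|\ge2$, let $h\in\NN$, and let $\delta\in(0,1]$. Then there is a nonempty affine $(F,h)$-sparse configuration $W$ such that every set of at least $\delta|W|$ of its points contains a copy of $F$.
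\end{prop}

\subsection{Locally chordal graphs}
In an $m$-partite graph, a \emph{chamber} is a clique meeting all parts, and a \emph{face of type $i$} is a clique meeting exactly the parts other than the $i$th. Graphs as in the next lemma go back to Januszkiewicz and \'Swi\k{a}tkowski~\cite{JS}. For completeness we include a proof, which follows Otto's construction of groups without short coset cycles~\cite{Ot}.

\begin{lemma}\label{lem:chordal}
For all integers $m\ge2$, $N\ge3$, and $d_1,\dots,d_m\ge1$ there is a finite $m$-partite graph with at least one chamber and without induced cycles of length $4,\dots,N$, in which every face of type $i$ lies in exactly $d_i$ chambers.
\end{lemma}

\begin{proof}
Let $\Phi$ be the free product of the groups $A_i=\ZZ/d_i\ZZ$. For $I\subseteq[m]$ let $\Phi_I$ be generated by the $A_i$ with $i\in I$, and let $\rho_I\colon\Phi\to\Phi_I$ be the retraction that kills the other factors. We call a finite quotient $\Gamma=\Phi/K$ \emph{admissible} if every $A_i$ embeds into it and $\rho_I(K)\subseteq K$ for all $I$. Let $\Gamma_I$ be the image of $\Phi_I$. Applying $\rho_I$ shows that $\Gamma_I\cap\Gamma_J=\Gamma_{I\cap J}$. Hence left cosets of $\Gamma_I$ and $\Gamma_J$ are disjoint or meet in a left coset of $\Gamma_{I\cap J}$.

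A \emph{chain} consists of $t\le N$ sets $I_j\subseteq[m]$ and left cosets $C_j$ of $\Gamma_{I_j}$ such that any two consecutive cosets meet, while no three consecutive cosets have a common element. Its \emph{rank} is $\max_j|I_j|$. Its \emph{unfolding} arises from disjoint copies of $C_1,\dots,C_t$ by identifying, for every $j<t$, the two copies of $C_j\cap C_{j+1}$. Only consecutive copies meet in the unfolding. We let $A_i$ act by right multiplication on the copies of those $C_j$ for which $i\in I_j$, and trivially on all other points. These rules agree on overlaps, so they define an action of $\Phi$.

We show by induction on $n\ge1$ that there is an admissible $\Gamma=\Phi/K$ such that
\begin{equation}\label{eq:chains}
	K\text{ acts trivially on the unfolding of every chain of rank less than }n.
\end{equation}
For $n=1$ take $\Gamma=\prod_iA_i$. Given $\Gamma$ for some $n$, let $K'$ consist of the elements of $K$ that act trivially on the unfoldings of all chains of rank at most $n$, and put $K''=\bigcap_I\rho_I^{-1}(K')\subseteq K'$. Then $\Gamma''=\Phi/K''$ is admissible. We claim that
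\begin{equation}\label{eq:stable}
	K\cap\Phi_J\subseteq K''\quad\text{whenever }|J|\le n\,.
\end{equation}
As every $\rho_I$ maps $K\cap\Phi_J$ into itself, it suffices to show $K\cap\Phi_J\subseteq K'$. Consider a chain of rank at most $n$ and a point $g$ in the copy of $C_j$. Put $C=g\Gamma_J$ and let $[a,b]$ be the largest interval containing $j$ such that $C\cap C_i\cap C_{i+1}\ne\varnothing$ for $a\le i<b$. The copies of $C\cap C_a,\dots,C\cap C_b$ form a $\Phi_J$-invariant set, on which $\Phi_J$ acts as on the unfolding of the chain with these cosets and the index sets $J\cap I_i$. If this chain has rank less than $n$, then $K\cap\Phi_J$ fixes $g$ by~\eqref{eq:chains}. Otherwise $J\subseteq I_i$, and hence $C\subseteq C_i$, for some $i\in[a,b]$. Then $[a,b]\subseteq[i-1,i+1]$ and the invariant set is just the copy of $C$ in $C_i$. There $\Phi_J$ acts by right multiplication, so $K\cap\Phi_J$ fixes $g$ again. This proves~\eqref{eq:stable}.

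By~\eqref{eq:stable}, the projection $\Gamma''\to\Gamma$ is injective on each coset of a chain of rank at most $n$ in $\Gamma''$. It maps the intersection of consecutive cosets onto the intersection of their images, since the latter is a coset of $\Gamma_{I_j\cap I_{j+1}}$. So the image is a chain with the same unfolding, on which $K''$ acts trivially. This completes the induction.

Now let $\Gamma$ satisfy~\eqref{eq:chains} for $n=m+1$. Then no chain with $t\ge3$ has $C_t\cap C_1\ne\varnothing$. Otherwise, choose $g_0=g_t\in C_t\cap C_1$, elements $g_j\in C_j\cap C_{j+1}$ for $0<j<t$, and words $w_j\in\Phi_{I_j}$ with $g_{j-1}w_j=g_j$. The product $w_1\cdots w_t$ lies in $K$, but it moves a point from the first copy of the unfolding into the last one.

In particular, three pairwise intersecting cosets have a common element. Replacing two cosets by their intersection, we see inductively that the same holds for any number of cosets. Let the $i$th part of our graph consist of the left cosets of $\Gamma_{[m]\setminus\{i\}}$, and join cosets that meet. Then chambers correspond to elements of $\Gamma$, and faces of type $i$ to cosets of $A_i$. An induced cycle of length $4,\dots,N$ would be a chain of the kind just excluded.
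\end{proof}

\subsection{Lifts}
When many copies of a configuration are glued along points, the identifications may far outnumber the available dimensions. It is therefore not clear that the vectors stay distinct, let alone that no new short relations arise. The following explicit representation takes care of both issues.

\begin{lemma}\label{lem:lift}
Let $n\ge2$, let $X$ be an $(F,n-1)$-sparse configuration with $m\ge2$ points, and let $d_x\in\NN$ for $x\in X$. Then there are a configuration $W$, a linear map $\lambda\colon\spn W\to\spn X$, and an arbitrarily large finite family $\Omega$ of embeddings $X\to W$ whose images cover $W$, such that the following hold.
\begin{enumerate}[label=\alabel]
\item\label{it:la} We have $\lambda\circ\phi=\mathrm{id}$ for all $\phi\in\Omega$, and every $p\in W$ lies in exactly $d_{\lambda(p)}$ of the sets $\phi(X)$.
\item\label{it:lb} The images of two distinct members of $\Omega$ share at most one point.
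\item\label{it:lc} If $S\subseteq W$ satisfies $|S|\le n$ and $S\notin\ccC$, then $|S|=n$ and $S\subseteq\phi(X)$ for some $\phi\in\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $U=\spn X$. Let $G$ be any $m$-partite graph with parts indexed by $X$, and write $x(u)$ for the index of the part containing the vertex $u$. In the space
\[
	U\oplus\bigoplus_{u\in V(G)}U/\spn{x(u)}
\]
we represent a face $\sigma$ of type $y$ by the vector whose first component is $y$, whose $u$-component is $y+\spn{x(u)}$ for $u\in\sigma$, and whose other components vanish. As the points of $X$ are nonproportional, the $u$-component is nonzero exactly for $u\in\sigma$. So distinct faces give nonproportional vectors. We join two faces if their union is a chamber and their types are adjacent in $X$. This defines a configuration $W(G)$.

For a chamber $Q$ and $v\in U$, let $\phi_Q(v)$ have first component $v$, have $u$-component $v+\spn{x(u)}$ for $u\in Q$, and vanish elsewhere. This map is linear and injective, and it sends $y\in X$ to the face of $Q$ of type $y$. Thus it embeds $X$ into $W(G)$.

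Call $G$ \emph{stacked} if it arises from a single chamber by repeatedly choosing a face and joining its vertices to a new vertex in the missing part. In this case $W(G)$ is an $X$-forest with the members $\phi_Q(X)$. Indeed, suppose that the new vertex $u$ extends the face $\sigma$ to the chamber $Q$. All old vectors have $u$-component zero, whereas $\phi_Q(v)$ has $u$-component zero only if $v\in\spn{x(u)}$, i.e., only if it is a multiple of the vector of $\sigma$. So the addition of $\phi_Q(X)$ is a free union.

Every chordal $m$-partite graph $G'$ is an induced subgraph of a stacked graph, with the parts respected. To see this, recall that $G'$ has a vertex $u$ whose neighbourhood $R$ is a clique. By induction, $G'-u$ is an induced subgraph of a stacked graph, and there the clique $R$ extends to a chamber. Replace the vertices of this chamber outside $R$ by new vertices, one at a time, treating the part of $u$ last. Each replacement is a stacking step, and the last new vertex can serve as $u$.

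Now let $G$ be the disjoint union of many copies of the graph that Lemma~\ref{lem:chordal} provides for $N=nm$ and the numbers $d_x$. Put $W=W(G)$, let $\Omega$ consist of the maps $\phi_Q$, and let $\lambda$ be the first component. Then~\ref{it:la} is clear, and~\ref{it:lb} holds because a chamber is the union of any two of its faces. If $S$ is a set of at most $n$ faces, then their union induces a chordal graph $G'$ in $G$. Let $G''$ be a stacked graph containing $G'$ as an induced subgraph. The configuration $S$ depends only on $G'$, so it is also a subset of the $X$-forest $W(G'')$. If $S\notin\ccC$, then by Fact~\ref{f:local} it consists of $n\ge2$ faces of one chamber of $G''$. This chamber lies in $G'$, and hence in $G$, which proves~\ref{it:lc}.
\end{proof}

We call $W$ a \emph{lift} of $X$ with \emph{degrees} $d_x$. Note that lifts of affine configurations are affine.

\subsection{Removing short relations}
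\begin{proof}[Proof of Proposition~\ref{prop:affine}]
Consider triples $(X,\ccX,w)$, where $X$ is a nonempty affine configuration, $\ccX$ is a family of copies of $F$ in $X$, and $w\colon X\to\QQ_{>0}$ is a weight function. A subset of $X$ is \emph{free} if it contains no member of $\ccX$. The triple is \emph{dense} if every free set has weight less than $\delta w(X)$. We first show by induction on $n\ge2$ that there is a dense triple in which $X$ is $(F,n)$-sparse.

For $n=2$ choose coordinates such that $F\subseteq\{1\}\times\ZZ^e$. Let $X=\{1\}\times[M]^e$ with the complete graph and constant weights, and let $\ccX$ consist of the homothetic copies of $F$. For large $M$ this triple is dense by the multidimensional Szemer\'edi theorem~\cite{FK}, which states that every subset of $[M]^e$ of density at least $\delta$ then contains a homothetic copy of a prescribed finite subset of $\ZZ^e$.

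Now let $n\ge3$. Call a set of $n$ points \emph{bad} if it is not in $\ccC$. In the next two claims, $(X,\ccX,w)$ is a dense triple and $X$ is $(F,n-1)$-sparse. We normalise $w(X)=1$, put $m=|X|$, and write $\delta'<\delta$ for the largest weight of a free set. For a lift we put $q=|\Omega|$. By Lemma~\ref{lem:lift}\ref{it:lc}, all lifts and their subsets are again $(F,n-1)$-sparse.

\begin{clm}\label{clm:one}
Some lift of $X$ carries a dense triple in which every bad set has two points that lie in no common member of the family.
\end{clm}

\begin{proof}
Take a lift $W$ with all degrees equal to a large integer $d$, so that $|W|=mq/d$. Put $w'(p)=d\,w(\lambda(p))$. Then $w'(Z)=\sum_{\phi\in\Omega}w(\phi^{-1}(Z))$ for all $Z\subseteq W$, and $w'(W)=q$. Choose $F_\phi\in\ccX$ uniformly and independently for each $\phi\in\Omega$, and let $\ccX'=\{\phi(F_\phi)\colon\phi\in\Omega\}$.

If $w'(Z)\ge\delta q$, then at least $(\delta-\delta')q$ of the sets $\phi^{-1}(Z)$ are not free. So $Z$ contains no member of $\ccX'$ with probability at most $\exp(-(\delta-\delta')q/|\ccX|)$. There are at most $2^{mq/d}$ sets $Z$. Hence for large $d$ some outcome makes $(W,\ccX',w')$ dense.

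A bad set $S$ lies in some $\phi(X)$, but not in $\phi(F_\phi)$. Take $u\in S\setminus\phi(F_\phi)$ and any other $v\in S$. By Lemma~\ref{lem:lift}\ref{it:lb}, no member of $\ccX'$ contains both.
\end{proof}

\begin{clm}\label{clm:two}
Let $D_1,D_2\subseteq X$ be disjoint and suppose that no member of $\ccX$ meets both. Then some subset $X'$ of a lift carries a dense triple $(X',\ccX',w')$ such that $\lambda$ maps every member of $\ccX'$ onto a member of $\ccX$, and every bad subset of $X'$ onto a bad subset of $X$ that misses $D_1$ or $D_2$.
\end{clm}

\begin{proof}
Put $D_0=X\setminus(D_1\cup D_2)$. Take a lift $W$ with degree $d$ on $D_0$ and degree $1$ elsewhere. Its set $W_0=W\cap\lambda^{-1}(D_0)$ of shared points has size at most $mq/d$. Choose $c(\phi)\in\{1,2\}$ uniformly and independently for each $\phi\in\Omega$ and put
\[
	X'=\bigcup_{\phi\in\Omega}\phi\bigl(D_0\cup D_{c(\phi)}\bigr)\,.
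\]
Let $\ccX'$ consist of the sets $\phi(F')$ with $F'\in\ccX$ and $F'\subseteq D_0\cup D_{c(\phi)}$. The assertions on $\lambda$ follow from Lemma~\ref{lem:lift}, since $X'\cap\phi(X)=\phi(D_0\cup D_{c(\phi)})$. Put $w'(p)=d\,w(\lambda(p))$ for $p\in W_0$, and $w'(p)=2w(\lambda(p))$ for the other points of $X'$.

For a free set $T\subseteq D_0$ and $j\in\{1,2\}$, let $g_j(T)$ be the largest weight of a set $T_j\subseteq D_j$ for which $T\cup T_j$ is free. As no member of $\ccX$ meets both $D_1$ and $D_2$, the set $T\cup T_1\cup T_2$ is then free too. Therefore
\begin{equation}\label{eq:mean}
	w(T)+g_1(T)+g_2(T)\le\delta'\,.
\end{equation}
If $Z\subseteq X'$ is free and $Z_0=Z\cap W_0$, then all sets $T_\phi=\phi^{-1}(Z_0)$ are free and
\begin{equation}\label{eq:sum}
	w'(Z)\le\sum_{\phi\in\Omega}\bigl(w(T_\phi)+2g_{c(\phi)}(T_\phi)\bigr)\,.
\end{equation}
Fix $\zeta>0$ with $\delta'+\zeta<\delta(1-\zeta)$. For any fixed $Z_0\subseteq W_0$ for which all $T_\phi$ are free, the summands in~\eqref{eq:sum} are independent, lie in $[0,2]$, and have mean at most $\delta'$ by~\eqref{eq:mean}. By Hoeffding's inequality, the sum exceeds $(\delta'+\zeta)q$ with probability at most $\exp(-\zeta^2q/2)$. Likewise,
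\[
	w'(X')=\sum_{\phi\in\Omega}\bigl(w(D_0)+2w(D_{c(\phi)})\bigr)
\]
has mean $q$, and it falls below $(1-\zeta)q$ with probability at most $\exp(-\zeta^2q/2)$. For large $d$ and $q$ we have $(2^{mq/d}+1)\exp(-\zeta^2q/2)<1$, so some outcome is dense.
\end{proof}

Let $(X_0,\ccX_0,w_0)$ be given by Claim~\ref{clm:one}. List its bad sets as $S_1,\dots,S_t$ and choose distinct $u_j,v_j\in S_j$ lying in no common member of $\ccX_0$. We construct dense triples $(X_j,\ccX_j,w_j)$ with $X_j$ being $(F,n-1)$-sparse, together with maps $\lambda_j\colon X_j\to X_0$ that send members of $\ccX_j$ onto members of $\ccX_0$ and each bad set onto one of $S_{j+1},\dots,S_t$. Start with $\lambda_0=\mathrm{id}$. To obtain $X_j$, apply Claim~\ref{clm:two} to $X_{j-1}$ with
\[
	D_1=\lambda_{j-1}^{-1}(u_j)\quad\text{and}\quad D_2=\lambda_{j-1}^{-1}(v_j)\,,
\]
and put $\lambda_j=\lambda_{j-1}\circ\lambda$. The last configuration $X_t$ has no bad sets, which completes the induction.

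It remains to dispose of the weights. Let $n=\max\{h,2\}$ and take a dense triple $(X,\ccX,w)$ in which $X$ is $(F,n)$-sparse. Choose $d$ such that all numbers $d_x=d/w(x)$ are integers, and let $W$ be a lift with these degrees. It is affine and, by Lemma~\ref{lem:lift}\ref{it:lc}, $(F,n)$-sparse. Every $Z\subseteq W$ satisfies $d|Z|=\sum_{\phi\in\Omega}w(\phi^{-1}(Z))$. Thus $|Z|\ge\delta|W|$ implies $w(\phi^{-1}(Z))\ge\delta w(X)$ for some $\phi$, and then $Z$ contains a copy of $F$.
\end{proof}

\section{Ramsey configurations with large free subsets}\label{sec:partite}

\subsection{The underlying hypergraph}
An $s$-graph is \emph{$r$-Ramsey} if every $r$-colouring of its vertices has a monochromatic edge. A \emph{homomorphism} sends edges to edges, respecting the order of their entries. Given a nonempty family $\ccI$ of subsets of $[s]$ that is closed under taking subsets, we call a set $Z$ of vertices an \emph{$\ccI$-set} if $\{i\colon v_i\in Z\}\in\ccI$ for every edge $(v_1,\dots,v_s)$. Preimages of $\ccI$-sets under homomorphisms are $\ccI$-sets.

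\begin{lemma}\label{lem:base}
For every finite $r$-Ramsey $s$-graph $H$, every such family $\ccI$, and every $\eps>0$ there is a finite $r$-Ramsey $s$-graph $H'$ that has a homomorphism to $H$ and a random $\ccI$-set containing each vertex with probability at least $\mu(\ccI)-\eps$.
\end{lemma}

We use sharp thresholds, in the spirit of Dinur and Safra~\cite{DS}. Let $\PP_p$ denote the distribution of a random subset of a finite set that contains each element independently with probability $p$. For an increasing family $\ccU$, the \emph{influence} of an element $t$ is
\[
	\PP_p(B\cup\{t\}\in\ccU)-\PP_p(B\setminus\{t\}\in\ccU)\,.
\]
We need the following qualitative form of a theorem of Talagrand~\cite{Ta}.

\begin{thm}\label{thm:talagrand}
For all $\kappa,M>0$ there is some $\eta>0$ with the following property. If $\ccU$ is increasing, both $p$ and $\PP_p(\ccU)$ lie in $[\kappa,1-\kappa]$, and $\frac{d}{dp}\PP_p(\ccU)\le M$, then some element has influence at least $\eta$ at $p$. \qed
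\end{thm}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Put $\mu=\mu(\ccI)$. We may assume $\eps<\mu<1$, as otherwise $H'=H$ works. Set $a=\mu-\eps/2$, $M=4/\eps$, and $\kappa=\min\{a,1-\mu,\frac1{2r},\frac1s\}$. Take $\eta$ from Theorem~\ref{thm:talagrand}, put
\[
	\tau=\min\Bigl\{\frac\eps4,\frac{a\eta(1-\mu)}{2M}\Bigr\}
	\quad\text{and}\quad
	\gamma=\frac{a\eta\tau}4\,,
\]
and let $n$ be large.

The vertices of $H'$ are the pairs $(v,A)$ with $v\in V(H)$, $A\subseteq[n]$, and $|A|\ge(\mu-\eps)n$. The pairs $(v_1,A_1),\dots,(v_s,A_s)$ form an edge if $(v_1,\dots,v_s)$ is an edge of $H$ and $\{i\colon t\in A_i\}\in\ccI$ for all $t\in[n]$. For uniformly random $t$, the set $\{(v,A)\colon t\in A\}$ is the required $\ccI$-set. It remains to find a monochromatic edge in a given $r$-colouring of $H'$.

For $J\subseteq[n]$, $v\in V(H)$, and a colour $c$, let $\ccU^J_{v,c}$ be the family of those $B\subseteq[n]\setminus J$ that have a subset $A$ for which $(v,A)$ is a vertex of colour $c$. Put
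\[
	\Psi(J)=\sum_{v,c}\int_a^\mu\PP_p(\ccU^J_{v,c})\,dp\,,
\]
where $\PP_p$ refers to the ground set $[n]\setminus J$. No integrand increases when $J$ grows. Choose $J$ so as to minimise $\Psi(J)+\gamma|J|$. Then $|J|\le r|V(H)|/\gamma$. As $n$ is large, a $\PP_a$-random subset of $[n]\setminus J$ has size at least $(\mu-\eps)n$ with probability at least $1/2$. So every $v$ has a colour $c(v)$ for which the family $\ccU_v=\ccU^J_{v,c(v)}$ satisfies $\PP_a(\ccU_v)\ge\frac1{2r}$. We claim that
\begin{equation}\label{eq:threshold}
	\PP_\mu(\ccU_v)>1-1/s\,.
\end{equation}

Suppose not, and write $f(p)=\PP_p(\ccU_v)$. Let $p$ maximise $f(p)-Mp$ on $[a,\mu]$. Then $p\le a+1/M=\mu-\eps/4$, and $f(p')-f(p)\le M(p'-p)$ for all $p'\in[p,\mu]$. By Theorem~\ref{thm:talagrand}, some $t\notin J$ has influence at least $\eta$ at $p$. Let $f_0$ and $f_1$ be the probabilities of $\ccU_v$ conditioned on the absence and the presence of $t$. Both functions are nondecreasing, $f_0\le f_1$, and $f(x)=xf_1(x)+(1-x)f_0(x)$. It follows that $f(p)-f_0(p)\ge a\eta$ and
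\[
	(1-\mu)\bigl(f_0(p')-f_0(p)\bigr)\le f(p')-f(p)\le M(p'-p)
	\quad\text{for }p'\in[p,\mu]\,.
\]
Hence $f-f_0\ge a\eta/2$ on $[p,p+\tau]$. Adding $t$ to $J$ replaces $f$ by $f_0$, and so it lowers $\Psi$ by at least $2\gamma$. This contradicts the choice of $J$ and proves~\eqref{eq:threshold}.

Since $H$ is $r$-Ramsey, it has an edge $(v_1,\dots,v_s)$ with $c(v_1)=\dots=c(v_s)$. Choose independent sets $I_t\in\ccI$ for $t\notin J$ from the distribution defining $\mu$, and put $B_i=\{t\colon i\in I_t\}$. Each $B_i$ has distribution $\PP_{p_i}$ for some $p_i\ge\mu$. By~\eqref{eq:threshold}, with positive probability $B_i\in\ccU_{v_i}$ for all $i$. Suitable subsets $A_i\subseteq B_i$ then yield a monochromatic edge of $H'$.
\end{proof}

\subsection{The partite construction}
Let $F=\{f_1,\dots,f_s\}$ be a complete configuration, let $H$ be a finite $r$-Ramsey $s$-graph, and let $h\ge2$. Suppose that $\xi\colon V(H)\to\NN$ is such that, for every edge $(v_1,\dots,v_s)$, the map $f_i\mapsto\xi(v_i)$ extends to a linear functional on $\spn F$. A \emph{picture} consists of an $(F,h)$-sparse configuration $P$, a family $\ccP$ of embeddings $F\to P$, and a map $\pi\colon P\to V(H)$ such that
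\begin{enumerate}[label=\nlabel]
\item\label{it:p1} every point and every edge of $P$ lies in $\alpha(F)$ for some $\alpha\in\ccP$,
\item\label{it:p2} $(\pi\alpha(f_1),\dots,\pi\alpha(f_s))$ is an edge of $H$ for every $\alpha\in\ccP$,
\item\label{it:p3} and $\xi\circ\pi$ extends to a linear functional on $\spn P$.
\end{enumerate}
By~\ref{it:p3}, the fibres of $\pi$ are affine even when $F$ is not. This is what lets us apply Proposition~\ref{prop:affine} to systems that are not invariant.

\begin{prop}\label{prop:picture}
There is a picture in which every $r$-colouring of $P$ makes $\alpha(F)$ monochromatic for some $\alpha\in\ccP$.
\end{prop}

\begin{proof}
The initial picture consists of one copy of $F$ for each edge of $H$, placed in independent subspaces and projected onto that edge. We show that for every picture $P$ and every $v\in V(H)$ there is a picture $P^*$ such that each $r$-colouring of $P^*$ yields a copy of the picture $P$, with its family and projection, whose fibre over $v$ is monochromatic. We apply this to all vertices of $H$ in turn. Going backwards through these steps, we find in every colouring of the last picture a copy of the initial picture in which the colour of a point depends only on its projection. A monochromatic edge of $H$ then finishes the proof.

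Put $V=\pi^{-1}(v)$. We may assume $|V|\ge2$. By~\ref{it:p1} and~\ref{it:p2}, the set $V$ spans no edge of $P$. Let $V^+$ be the same set of vectors with the complete graph. Fix a decomposition $\spn P=\spn V\oplus C$ and write $p=p'+p''$ accordingly.

Suppose that $\ccA$ is a family of embeddings of $V^+$ with distinct images into some configuration $A$. Take a copy $C_\iota$ of $C$ for each $\iota\in\ccA$, and extend $\iota$ to the injective linear map
\[
	\hat\iota\colon\spn P\to\spn A\oplus\bigoplus_{\iota'\in\ccA}C_{\iota'}\,,
	\qquad \hat\iota(p)=\iota(p')+(p'')_\iota\,.
\]
Let $P[\ccA]$ consist of the \emph{old} points $\bigcup_\iota\iota(V)$ and one \emph{new} point $\hat\iota(p)$ for each $\iota\in\ccA$ and $p\in P\setminus V$. Its edges are the images of the edges of $P$. For the moment we regard new points as formally distinct from each other and from the old points. Every edge has a new end point, which belongs to only one of the sets $\hat\iota(P)$. Hence $P[\ccA']$ is an induced subgraph of $P[\ccA]$ whenever $\ccA'\subseteq\ccA$.

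If $A$ is a $V^+$-forest and $\ccA$ consists of one isomorphism onto each member, then $P[\ccA]$ is a configuration and, in fact, a $P$-forest. For one member this is clear. For a free union $A=A_1\cup A_2$, the spans of the corresponding sets $P[\ccA_1]$ and $P[\ccA_2]$ meet in $\spn{A_1}\cap\spn{A_2}=\spn{A_1\cap A_2}$. By induction, the only point of either set in this subspace is the common point of $A_1$ and $A_2$, if there is one. So formally distinct points are nonproportional, and the union is free.

Proposition~\ref{prop:affine} with $\delta=1/r$ gives an affine $(V^+,h|V|)$-sparse configuration $W$, every $r$-colouring of which has a monochromatic copy of $V^+$. Let $\ccW$ contain one isomorphism onto each copy of $V^+$ in $W$, and put $P^*=P[\ccW]$.

Consider $\ccA\subseteq\ccW$ with $|\ccA|\le h$. The union of the images of $\ccA$ embeds into a $V^+$-forest. These images are cliques of size $|V|$, so they are mapped onto distinct members. By the previous paragraph, $P[\ccA]$ therefore embeds into a $P$-forest, which is $(F,h)$-sparse by Fact~\ref{f:local}. Any $h$ points of $P^*$ lie in such a set $P[\ccA]$. As $h\ge2$, this shows that $P^*$ is a configuration and that it is $(F,h)$-sparse.

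We equip $P^*$ with the embeddings $\hat\iota\circ\alpha$, for $\iota\in\ccW$ and $\alpha\in\ccP$, and with the projection $\hat\iota(p)\mapsto\pi(p)$. Conditions~\ref{it:p1} and~\ref{it:p2} are inherited. For~\ref{it:p3}, use on $\spn W$ the functional with the constant value $\xi(v)$ on $W$, and on each $C_\iota$ the restriction of the old functional to $C$. Finally, extend a given colouring of $P^*$ arbitrarily to $W$. Then some $\iota(V)$ is monochromatic, and $\hat\iota(P)$ is the desired copy of $P$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

Let $L$ be regular or invariant. Let $f_1,\dots,f_s$ be the coordinate functionals on the space of rational solutions of $L$. The linear relations among these vectors are precisely the consequences of $L$. The vectors are distinct and nonzero, because $L$ has a proper solution in $\NN$. If $f_i=cf_j$ with $i\ne j$, then $c>0$ and $c\ne1$. This is impossible for invariant $L$. For regular $L$ it is ruled out by colouring $x$ with the parity of $\lfloor\log_cx\rfloor$.

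Thus $F=\{f_1,\dots,f_s\}$ with the complete graph is a configuration, and every nonzero consequence of $L$ has at least three terms. If $L$ is invariant, then evaluation at $(1,\dots,1)$ shows that $F$ is affine. Ordering each member of an $F$-forest by an isomorphism with $F$, we obtain a forest in the sense of Definition~\ref{dfn:forest} whose forced equations are exactly the linear relations among its points.

\begin{fact}\label{f:leaves}
Suppose that every nonzero consequence of $L$ has at least $c\ge3$ terms. Then a nonzero forced equation in a forest is a consequence of $L$ on a single edge or has at least $2c-2$ terms. In both cases, two of its variables lie on a common edge.
\end{fact}

\begin{proof}
Write the equation as a sum of nonzero consequences on distinct edges. If at least two edges are used, then two of them are \emph{leaves}, i.e., meet the union of the other edges used in at most one vertex. Each leaf contributes at least $c-1$ terms that occur in no other summand.
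\end{proof}

\begin{fact}\label{f:integers}
Let $h\in\NN$, and let $P_1,P_2,\dots$ be finitely or countably many configurations in independent subspaces, each admitting a linear functional that is positive on it. Then there is a linear functional $\theta$ that maps $P=\bigcup_jP_j$ injectively into $\NN$ such that every finite relation $\sum_pc_p\theta(p)=0$ with integers $c_p\in[-h,h]$ implies $\sum_pc_pp=0$. If all $P_j$ are $(F,h)$-sparse, then $\theta(P)$ is $(L,h)$-sparse.
\end{fact}

\begin{proof}
The functionals on $\spn{P_j}$ that are positive on $P_j$ form a nonempty open cone. Choose a rational one that vanishes on none of the finitely many nonzero vectors $\sum_{p\in P_j}c_pp$ with integers $|c_p|\le h$. Scale it so that its values on $P_j$ are multiples of an integer exceeding $h\sum_{i<j}\sum_{p\in P_i}\theta(p)$. In a relation $\sum_pc_p\theta(p)=0$, the part belonging to the last $P_j$ involved has to vanish on its own, and we conclude by induction. Injectivity is a special case. The last assertion holds because $\ccC$ is closed under free unions.
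\end{proof}

Being linear and injective, $\theta$ maps every copy of $F$ onto the entries of a proper solution of $L$.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We may assume $\delta\le1$. Apply Fact~\ref{f:integers} to the configuration $W$ from Proposition~\ref{prop:affine} and put $X=\theta(W)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $h>s$. Fix $r$. By compactness, the proper solutions of $L$ in some finite subset of $\NN$ form an $r$-Ramsey $s$-graph. Apply Lemma~\ref{lem:base} successively for each of the finitely many families $\ccI$. We obtain an $r$-Ramsey $s$-graph $H$ with a map $\xi\colon V(H)\to\NN$ sending edges to solutions, such that for every $\ccI$ some random $\ccI$-set contains each vertex with probability at least $\mu(\ccI)-\eps$. Let $P_r$ be the picture that Proposition~\ref{prop:picture} provides.

Place the pictures $P_r$ in independent subspaces. Let $P$ be their union and let $\ccP$ be the union of their families of embeddings. By~\ref{it:p3} we can apply Fact~\ref{f:integers}, and $X=\theta(P)$ satisfies~\ref{it:ramsey} and~\ref{it:sparse}.

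Now fix $\ccI$ and weights on a finite set $Y\subseteq P$. Pulling back the random $\ccI$-sets by means of~\ref{it:p2} and averaging, we find a set $Z\subseteq Y$ that carries a proportion of at least $\mu(\ccI)-\eps$ of the weight and satisfies
\begin{equation}\label{eq:traces}
	\{i\colon\alpha(f_i)\in Z\}\in\ccI\quad\text{for all }\alpha\in\ccP\,.
\end{equation}

For~\ref{it:indep}, let $\ccI$ consist of the sets of size at most one, so that $\mu(\ccI)=1/s$. By~\ref{it:p1}, the set $Z$ spans no edge. Any $h$ or fewer of its points embed into an $F$-forest, and there no two of them lie in a common member. By Fact~\ref{f:leaves} they are linearly independent. Hence $\theta(Z)$ is $h$-independent.

For~\ref{it:local}, we first note that every clique $Q$ of $P$ lies in some $\alpha(F)$ with $\alpha\in\ccP$. By~\ref{it:p1} we may assume that $\alpha(F)$ contains two points of $Q$. For any $u\in Q$, the set $\alpha(F)\cup\{u\}$ embeds into an $F$-forest, as $h>s$. There $\alpha(F)$ becomes a member, and $u$ lies in a member sharing two points with it. These members coincide, so $u\in\alpha(F)$.

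Let $\ccI$ be the family defining $\mu(L,\ccE)$, and suppose that $\theta(Z)$ contains a proper solution of a system in $\ccE$. The corresponding points of $Z$ satisfy the same equations and embed into an $F$-forest. Since $\ccE$ is local, they form a clique, and so they lie in some $\alpha(F)$. This contradicts~\eqref{eq:traces}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sidon}]
Let $L$ be an invariant system whose solutions are the tuples $(a+bx)_{x\in B}$, and apply Theorem~\ref{thm:density} with $h=2k$. The coefficients of a consequence of $L$ sum to zero and give a relation in $B$. As $B$ is a $B_k$-set, every nonzero integral consequence has $\ell^1$-norm at least $2k+2$.

If $X$ were not a $B_k$-set, some forest would have a nonzero integral forced equation of norm at most $2k$. It cannot come from a single edge, so its decomposition in the proof of Fact~\ref{f:leaves} has two leaves. On each leaf, all coefficients but at most one survive in the sum. Because they add up to zero, all of them are integers, and the surviving ones make up at least half of the norm. The two leaves thus contribute at least $2k+2$, which is a contradiction.
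\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In~\ref{it:exa}, Fact~\ref{f:leaves} applies with $c=s$. This gives the second assertion and shows that $\{L\}$ is local. The associated family $\ccI$ consists of all proper subsets of $[s]$, whence $\mu(L,\{L\})=1-1/s$.

In~\ref{it:exb}, Fact~\ref{f:leaves} with $c=3$ shows that any three consecutive terms of a progression in a forest lie on one edge. Edges sharing two vertices coincide, so the system describing progressions of length $j$ is local. Its constant is $1/\chi^*$ by definition.

In~\ref{it:exc}, the variables of $L$ form $\ell$ rows of length $k$. Fact~\ref{f:leaves} applies with $c=2k$, and the consequences with exactly $2k$ terms are the multiples of differences of two rows. So if two different $k$-term sums are forced to be equal in a forest, then they are two rows of one edge. As a row determines its edge, at most $\ell$ sums can agree. Hence $X$ is a $B_{k,\ell}$-set once $h\ge k(\ell+1)$. Moreover, the equation $x_1+\dots+x_k=y_1+\dots+y_k$ is local, and subsets of $X$ without proper solutions of it are $B_k$-sets. Keeping a random row and deleting a random element from every other row shows that its constant is at least $1-\frac{\ell-1}{k\ell}$.
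\end{proof}

\begin{proof}[Proof of Fact~\ref{f:unavoidable}]
We use induction on the number of edges, simultaneously for all $X$. Forests without edges embed because $X$ is infinite. Any other forest $T$ has an edge $e$ and an index $i$ such that only the $i$th vertex of $e$ can lie on further edges. Let $T'$ arise by deleting $e$ and its other vertices.

Let $X_0$ be the set of those $x\in X$ for which some set $B_x\subseteq X\setminus\{x\}$ of size at most $|V(T)|$ meets every proper solution in $X$ with $i$th entry $x$. The digraph joining each $x\in X_0$ to $B_x$ has bounded outdegree, and hence finite chromatic number. A proper colouring of it leaves no monochromatic proper solution in $X_0$. Consequently $X\setminus X_0\lra(L)_r$ for every $r$, and $T'$ embeds into $X\setminus X_0$. The image $x$ of the $i$th vertex of $e$ is not in $X_0$. So some proper solution with $i$th entry $x$ avoids the rest of the image of $T'$, and it extends the embedding to $T$.
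\end{proof}

\end{document}
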